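\documentclass[paper=a4]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,paralist,algorithm,algpseudocode}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\inn}{\operatorname{in}}
\newcommand{\out}{\operatorname{out}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\tS}{\widetilde{S}}

\title{Deterministic Edge-Connectivity in Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that computes the edge-connectivity of an undirected multigraph, together with a minimum cut, in linear time. Hence $k$-edge-connectivity can be decided in time $O(n+m)$, with a constant that does not depend on $k$. Deterministic linear time was previously known for fixed $k$. For unbounded $k$, the best bound was $O(m\log^2 n(\log\log n)^2)$, and it required a simple graph.

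On graphs with integer edge weights, the same algorithm finds a minimum cut deterministically in time $O(m\log n)$.
\end{abstract}

\section{Introduction}

The edge-connectivity of a graph is the number of edges that must fail before the graph falls apart. Whether this number is at least two or at least three can be decided by depth-first search. Mehlhorn, Neumann, and Schmidt~\cite{MNS} showed that for $3$-edge-connectivity the answer can even be certified in linear time, and they asked about larger $k$. Behind this lies a more basic question: can $k$-edge-connectivity be decided in linear time, and without error, for all $k$? The known linear time algorithms either have a constant that grows exponentially with $k$~\cite{Korhonen} or are randomized and may err~\cite{GH}.

Our main result is a deterministic algorithm that finds a minimum cut of a multigraph with $n$ vertices and $m$ edges in time $O(n+m)$. For weighted graphs it takes time $O(m\log n)$. The algorithm does not output a construction sequence, and its constants are far too large for practical use.

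The algorithm works in rounds. A round inspects some candidate cuts and then shrinks the graph by a constant factor, such that a minimum cut is either found or preserved. There are three ingredients. First, a constant number of maximum adjacency orderings of a random walk graph yield partitions whose classes a light cut can split only very unevenly. Unless the graph has many \emph{protrusions}, i.e., pieces of large constant size with a small boundary, this tells us how to contract half of the graph. Second, a protrusion either admits a contraction or contains a path-like piece, which we call a \emph{window}. Third, the middle of a window can either be replaced by a path, or the minimum cuts through it can be found directly.

Section~\ref{sec:prelim} collects tools, and Section~\ref{sec:strands} describes how we handle the paths that we create. The partitions are constructed in Section~\ref{sec:partitions} and applied in Section~\ref{sec:few}. Sections~\ref{sec:classification} and~\ref{sec:windows} treat protrusions and windows. Section~\ref{sec:algorithm} assembles the algorithm. Two subroutines are deferred to the appendix.

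\section{Related Work}

Linear time algorithms for $3$-edge-connectivity are surveyed in~\cite{MNS}. The cases $k=4$ and $k=5$ were solved in~\cite{GIK,NRSS} and~\cite{Kosinas}. Korhonen~\cite{Korhonen} handles every $k$ in time $k^{O(k^2)}n+O(m)$.

Gabow~\cite{Gabow} computes the edge-connectivity $\lambda$ in time $O(m+\lambda^2n\log(n/\lambda))$. Kawarabayashi and Thorup~\cite{KT} gave the first deterministic near-linear algorithm for simple graphs, and Henzinger, Rao, and Wang~\cite{HRW} improved the time to $O(m\log^2n(\log\log n)^2)$. For weighted graphs, Henzinger, Li, Rao, and Wang~\cite{HLRW} achieve deterministic time $m\log^{O(1)}n$. Monte Carlo algorithms run in time $O(m\log^3n)$~\cite{Karger}, $O(m\log^2n)$~\cite{GMW}, and, for simple graphs, $O(m\log n)$~\cite{GNT}. Very recently, Gholami and Hajiaghayi~\cite{GH} reached linear time with randomization; on weighted graphs the success probability is constant.

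The plan of contracting the cores of clusters that light cuts can barely enter is due to~\cite{KT}. Our partitions and their refinement are modeled on the strong clusters of~\cite{HLRW}, but are computed differently. The term protrusion, and the idea of shrinking such pieces, come from kernelization~\cite{Meta}.

\section{Preliminaries}\label{sec:prelim}

Graphs are undirected, have positive edge weights $c$, and may have parallel edges. Loops created by contractions are dropped. We use a word RAM with constant time arithmetic, in which each input weight fits into a word.

A \emph{bundle} is the set of all edges between two vertices. For disjoint vertex sets, $c(A,B)$ is the weight of the edges between them. Let $\delta(A)$ be the set of edges leaving $A$, let $d(A)$ be its weight, and let $\vol(A)=\sum_{v\in A}d(v)$. A \emph{cut} is a set $S$ with $\emptyset\ne S\ne V$. Its \emph{sides} are $S$ and $V\setminus S$, and it \emph{splits} the sets that meet both sides. The following standard inequalities~\cite{Lovasz} are verified edge by edge:
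\begin{gather}
d(A\cap B)+d(A\cup B)\le d(A)+d(B),\qquad d(A\setminus B)+d(B\setminus A)\le d(A)+d(B),\label{eq:two}\\
\begin{split}
d(A\setminus(B\cup C))+d(B\setminus(A\cup C))+d(C\setminus(A\cup B))+d(A\cap B\cap C)\qquad\\
\le d(A)+d(B)+d(C).
\end{split}\label{eq:three}
\end{gather}
If no cut is lighter than $1$, then the sides of a light cut $S$ are well connected: for $\emptyset\ne Z\subsetneq S$,
\begin{equation}\label{eq:side}
c(Z,S\setminus Z)=\tfrac12\bigl(d(Z)+d(S\setminus Z)-d(S)\bigr)\ge 1-\tfrac12 d(S).
\end{equation}

A \emph{maximum adjacency ordering} (MA-ordering) repeatedly appends a vertex $v$ whose weight $a(v)$ to the earlier vertices is largest. Breaking the ordering in front of every $v$ with $a(v)\le\tau$ yields the \emph{$\tau$-runs}. Each vertex has weight at most $\tau$ to earlier runs, so the edges between runs weigh at most $\tau n$.

To compute an MA-ordering in time $O(n+m)$, we fix a constant $\sigma>0$, round all weights down to multiples of $\sigma c(E)/m$, and use a bucket queue. We call this \emph{rounding with precision $\sigma$}. It discards weight at most $\sigma c(E)$ and makes no cut or bundle heavier.

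\begin{lemma}[Nagamochi and Ibaraki~\cite{NI}]\label{lem:NI}
No cut of weight at most $\tau$ splits a $\tau$-run.
\end{lemma}

We need a variant that tolerates exceptional vertices. Its proof follows the induction of Stoer and Wagner~\cite{SW}. Fix an MA-ordering and vertex sets $S$ and $B$. Let $v_0$ be the first vertex outside $B$. A later vertex outside $B$ is a \emph{switch} if $S$ separates it from the preceding vertex outside $B$. Let $v_1,v_2,\ldots$ be the switches, and let $E_i$ consist of the edges from $v_i$ to $v_{i-1}$ and to the vertices between the two.

\begin{lemma}\label{lem:switch}
Let every bundle weigh at most $\mu$. The edges of $E_1\cup E_2\cup\cdots$ without an end in $B$ lie in $\delta(S)$. If their weight is $x$, then $a(v_i)\le\mu|B|+x$ for all $i$.
\end{lemma}
\begin{proof}
The first claim holds by the definition of a switch. Since $v_{i-1}$ was chosen when $v_i$ was available, $a(v_i)\le a(v_{i-1})+c(E_i)$. Thus $a(v_i)\le a(v_0)+c(E_1)+\dots+c(E_i)$. Each vertex of $B$ contributes at most one bundle to this sum, and the remaining edges contribute at most $x$.
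\end{proof}

\section{Strand Decompositions}\label{sec:strands}

Let $\eps=10^{-7}$ and $\alpha=3\eps$. Until Section~\ref{sec:algorithm}, we assume that the input is \emph{normalized}: its weights are multiples of $1/k$ for an integer $k$, no edge is heavier than $2$, and the minimum cut weight $\lambda$ satisfies $1\le\lambda\le1+\eps$.

We modify the current graph $G$ by contractions and by one further operation. To \emph{straighten} an ordered set $X=(x_1,\ldots,x_p)$ that induces a connected subgraph, we replace the edges inside $X$ by a path. The edge $x_ix_{i+1}$ gets weight $c(\{x_1,\ldots,x_i\},\{x_{i+1},\ldots,x_p\})$. This amounts to rerouting every edge inside $X$ along the path. Hence no cut becomes lighter, and a cut that meets $X$ in a prefix or suffix keeps its weight.

Every cut of $G$ therefore yields a cut of the input that is no heavier. In particular, $G$ has no cut lighter than $1$. A cut of $G$ is \emph{optimal} if its weight is $\lambda$.

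We maintain a partition of $V(G)$ into \emph{strands}. A strand is a single vertex or a sequence $Q=(v_1,\ldots,v_\ell)$, with prefixes $Q_i=\{v_1,\ldots,v_i\}$, such that
\begin{compactenum}[(i)]
\item the edges inside $Q$ form the path $v_1\cdots v_\ell$, with weights $c_1,\ldots,c_{\ell-1}$,
\item $c(Q_i,V\setminus Q)\le c_i+\eps$ for $i<\ell$, and
\item $d(Q)\le3$, and each inner vertex of the path has an edge that leaves $Q$.
\end{compactenum}
Since $1\le d(Q_i)\le2c_i+\eps$, every \emph{strand edge} $v_iv_{i+1}$ weighs at least $(1-\eps)/2$.

Let $\Gamma$ be obtained from $G$ by contracting each strand, and let $W$ be the total weight of $\Gamma$. This is our measure of progress. We identify sets of strands with their unions and take volumes in $\Gamma$. As long as there are at least two strands, there are at most $2W$ of them, and $G$ has $O(kW)$ edges by (iii). In the following lemmas, \emph{linear time} refers to the current number of edges.

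Let $s_0\le s_1$ be constants that are fixed later. An optimal cut is \emph{local} if one of its sides is contained in a set of strands of volume at most $s_1+6$. All other optimal cuts are \emph{global}. An operation is \emph{safe} if every global cut survives it with the same weight. For a cut $S$, let $\tS$ be the set of strands whose last vertex lies in $S$.

\begin{lemma}\label{lem:round}
Let $S$ be an optimal cut.
\begin{compactenum}[(1)]
\item Either a side of $S$ is a subpath of a strand, or $\delta(S)$ contains at most two strand edges and no two of the same strand.
\item If $S$ is global, then $d(\tS)\le1+\alpha$, and both sides of $\tS$ have volume more than $s_1$. Each strand split by $S$ is incident to edges of $\delta(\tS)$ of total weight at least $0.4$.
\end{compactenum}
\end{lemma}
\begin{proof}
(1): Three strand edges are too heavy. Suppose that $\delta(S)$ contains the $i$-th and the $j$-th edge of $Q$, where $i<j$, and let $I=Q_j\setminus Q_i$. Then
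\[
c(I,V\setminus Q)=c(Q_j,V\setminus Q)-c(Q_i,V\setminus Q)\le(c_j+\eps)-(1-c_i)\le2\eps .
\]
By~\eqref{eq:side}, the side that contains $I$ is equal to $I$.

(2): We obtain $\tS$ by moving a prefix of each split strand to the other side. By (ii), a move adds at most $\eps$ to the weight. The split strands have total volume at most $6$, which gives the claim on volumes. Now fix a split strand and move its prefix last. Just before this move, \eqref{eq:side} shows that the prefix has weight at least $0.4$ to the rest of its side. These edges end up in $\delta(\tS)$.
\end{proof}

\begin{lemma}\label{lem:contract}
Let $U$ be a set of strands. Let $E_0$ be a set of edges of $\Gamma$ that contains $\delta(U)$ and, for every global cut $S$, the edges of $\delta(\tS)$ inside $U$. Then safe contractions inside $U$ reduce the weight of $\Gamma[U]$ to at most $16c(E_0)$.
\end{lemma}
\begin{proof}
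Call a strand in $U$ \emph{firm} if it is a single vertex or if its edges in $E_0$ weigh less than $0.4$. By Lemma~\ref{lem:round}, no global cut splits a firm strand. Whenever two firm strands are joined by an edge outside $E_0$, we may thus contract both into one vertex. At most $5c(E_0)$ strands in $U$ are not firm, and each of them has degree at most $3$.
\end{proof}

We turn to local cuts. For a constant $s$, let $\cZ(s)$ be the family of sets of strands that have volume at most $s$ and are connected in $\Gamma$ by bundles of weight at least $1/(100s^2)$. Such a set has at most $s$ elements, and each element is incident to at most $100s^3$ such bundles. Hence a strand lies in at most $f(s)$ members of $\cZ(s)$, for some function $f$, and $\cZ(s)$ can be listed in linear time.

\begin{lemma}\label{lem:evaluate}
Let $Z$ be a set of $O(1)$ strands, and let $V_1,V_2$ partition the other vertices, where empty parts are allowed. Suppose that $c(V_1,V_2)$ is known and that membership in $V_1$ can be tested in constant time. In time linear in the number of edges with an end in $Z$, we can find a cut that is optimal if some optimal cut splits neither $V_1$ nor $V_2$.
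\end{lemma}
\begin{proof}
Contract $V_1$ and $V_2$. There are $O(1)$ ways to arrange these vertices and the strands of $Z$, each in either direction, in a cyclic order. By Lemma~\ref{lem:round}(1), the optimal cut is an interval in one of these orders. Lemma~\ref{lem:sweep} in the appendix finds the lightest interval of each order.
\end{proof}

\begin{corollary}\label{cor:local}
In linear time, we can find a cut that is optimal if a local cut exists.
\end{corollary}
\begin{proof}
Let $Z$ be the set of strands that meet the small side of a local cut. By~\eqref{eq:side}, every bipartition of $Z$ is crossed by weight at least $0.49$. Hence $Z\in\cZ(s_1+6)$. Apply Lemma~\ref{lem:evaluate}, with $V_2=\emptyset$, to all members of this family.
\end{proof}

\section{Partitions from Random Walks}\label{sec:partitions}

A cut $S$ \emph{$s$-grazes} a partition if $\min\{\vol(X\cap S),\vol(X\setminus S)\}\le s$ for every class $X$. Edges between different classes are \emph{crossing}. The walks in the next proof are not sampled. We compute their distributions exactly.

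\begin{lemma}\label{lem:partitions}
For every $\eta\in(0,1)$ there are constants $q$ and $s$ with the following property. In linear time, we can compute $q$ partitions of $V(\Gamma)$, each of crossing weight at most $\eta W$, such that every cut of $\Gamma$ of weight at most $2$ $s$-grazes at least $2q/3$ of them.
\end{lemma}
\begin{proof}
It suffices to obtain crossing weight $O(\eta W)$ with an absolute constant. Fix a cut $S$ of weight at most $2$ for the analysis.

\emph{Bounding the degrees.} Replace each vertex $v$ by $\lceil d(v)\rceil$ copies, and distribute its edges such that each copy receives weight at most $3$. Join the copies by a multigraph with unit weights and bounded degree in which every set of at most half of the copies has at least as many leaving edges as elements. Such expanders can be built in linear time for every size~\cite{GG,CGLNPS}. The resulting graph $H$ has $n'\le4W$ vertices, and its weighted degrees are at most an absolute constant $\Delta\ge8$. We lift $S$ to $H$ by keeping the copies of each vertex together.

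Let $\rho=1-\eta^2/(2\Delta^2)$. For an integer $r$, let $q=\lceil6r/\eta\rceil$ and $\beta=\eta/(2q)$. We choose first $r$ large and then $\kappa>0$ small, such that
\begin{equation}\label{eq:mu}
\mu:=4(\rho^{r-1}+r\kappa)\le\beta^2/(2r).
\end{equation}
A bundle of $H$ is \emph{heavy} if it weighs at least $\kappa$, and \emph{light} otherwise. At most $b=(1+\Delta/\kappa)^r$ vertices can be reached from a vertex along $r$ or fewer heavy bundles.

\emph{Peeling.} The \emph{leak} of a set $Z$ is the sum, over $v\in Z$, of the weights of the bundles at $v$ that are light or leave $Z$. As long as some set $Z$ of at most $b$ vertices is connected by heavy bundles and has leak at most $\eta|Z|$ in the remaining graph, we delete $Z$. It becomes a class in all $q$ partitions. This creates crossing weight at most $\eta n'$. Each vertex lies in $O(1)$ candidate sets, so all leaks can be maintained in linear time. Let $H'$ be the graph that remains.

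\emph{The walk graph.} Consider the walk on $H'$ that moves from $u$ to $v$ with probability $c(u,v)/\Delta$ and otherwise stays at $u$. Its matrix is symmetric and doubly stochastic. Write it as $M_h+M_l$, where $M_l$ contains the moves along light bundles. Stop the walk after its first light move or after $i$ steps, whichever comes first. The probability that the walk from $u$ ends at $v$ is the entry $\pi_i(u,v)$ of
\[
\pi_i=M_h^i+\sum_{j<i}M_h^jM_l .
\]
The graph $L$ on $V(H')$ has, for each ordered pair $u\ne v$, an edge of weight $\pi_r(u,v)+\pi_{r-1}(u,v)$, if this is positive. Its total weight is at most $2n'$. It can be built in linear time, because $M_h^j$ has at most $b$ nonzero entries per row and column. We need three properties of $L$.

(a) \emph{Every bundle of $L$ weighs at most $\mu$.} We use the Dirichlet form of Cheeger's inequality~\cite{LS}: if a symmetric substochastic matrix $M$ satisfies $\sum_{u\in Z}(1-\sum_{v\in Z}M(u,v))\ge\phi|Z|$ for all index sets $Z$, then its spectral radius is at most $1-\phi^2/2$. Leaks add up over the components formed by heavy bundles. Hence the restriction of $M_h$ to any $b$ or fewer vertices satisfies the hypothesis with $\phi=\eta/\Delta$, and so $M_h^i(u,v)\le\rho^i$ for $i\le r$. All entries of $M_h^jM_l$ are at most $\kappa$.

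(b) \emph{The edges of $L$ that cross $S$ weigh at most $r$.} Start one walk at each vertex. In each step, the expected number of walks that cross $S$ is at most $4/\Delta$. The total for $\pi_r$ and $\pi_{r-1}$ is at most $8r/\Delta$.

(c) \emph{A partition with crossing weight $x$ in $L$ has crossing weight at most $\Delta x/2$ in $H'$.} Start one walk of at most $r$ steps at each vertex. The expected number of walks whose first step $u\to u'$ changes the class is $2/\Delta$ times the crossing weight in $H'$. Such a walk ends outside the class of $u$, or its first step is not light and it ends outside the class of $u'$. The expected numbers of these two events are at most the crossing weights of $\pi_r$ and $\pi_{r-1}$, respectively.

\emph{The passes.} Round $L$ with precision $\eta/2$ and make $q$ passes. A pass computes an MA-ordering of $L$ and outputs its $\eta$-runs. Then, for each vertex $v$, it lists the edges from $v$ to earlier vertices in the order of their other ends. It deletes from $L$ the longest final segment of this list that weighs at most $2\beta$. All passes together delete weight at most $\eta n'$. Each partition therefore has crossing weight at most $3\eta n'$ in the original $L$, and by (c) it has crossing weight $O(\eta W)$ in $H$.

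Let $B$ be the set of vertices whose edges across $S$ in the original $L$ weigh more than $\beta$. By (b) and~\eqref{eq:mu}, we have $|B|\le2r/\beta$ and $\mu|B|\le\beta$. In any pass, each set $E_i$ of Lemma~\ref{lem:switch} thus weighs at most $2\beta$. It is a final segment of the list of $v_i$, so the pass deletes it.

Call a pass \emph{good} if the edges across $S$ that it deletes weigh at most $\eta/2$. By (b), at most $2r/\eta\le q/3$ passes are not good. In a good pass, Lemma~\ref{lem:switch} gives $a(v)\le\beta+\eta/2\le\eta$ for every switch $v$. Every switch then starts a run, so the vertices of a run that are not in $B$ lie on one side of $S$. Moreover, $S$ splits at most $2/\kappa$ peeled sets. Let $B'$ be the union of $B$ and these sets; its size is bounded by a constant. For each class $X$ of a good pass, $S$ does not split $X\setminus B'$.

\emph{Returning to $\Gamma$.} Put $v$ into the class that contains more than half of its copies, or into a class of its own if there is none. By expansion, the number of copies that are not in the class of their vertex is at most twice the crossing weight in $H$. Each copy carries weight at most $3$, so the crossing weight in $\Gamma$ is $O(\eta W)$. The vertices with more than half of their copies in $B'$ have volume at most $2|B'|$. Every other vertex is alone in its class or has a copy outside $B'$ in its class. Hence $S$ $2|B'|$-grazes the partition of every good pass.
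\end{proof}

\section{Graphs with Few Protrusions}\label{sec:few}

The constant $s_0$ is determined in Lemma~\ref{lem:classify} and depends only on $\eps$. Let $\eta=1/(2000s_0^2f(s_0))$. Let $s_1$ be at least $8/\eta$ and at least the constant $s$ of Lemma~\ref{lem:partitions}, and let $\gamma=1/(100s_1^2f(s_1))$. A \emph{protrusion} is a set $P\in\cZ(s_1)$ with $\vol(P)>s_0$ and $1\le d(P)\le10$.

\begin{lemma}\label{lem:few}
If a maximal family of disjoint protrusions has fewer than $\gamma W$ members, then safe contractions that halve $W$ can be found in linear time.
\end{lemma}
\begin{proof}
We first refine each partition of Lemma~\ref{lem:partitions}. For a subset $Z$ of a class $X$, let the \emph{mass} of $Z$ be $c(Z,V\setminus X)+\eta\vol(Z)$. As long as a class $X$ has a subset $Z\in\cZ(s_1)$ such that $c(Z,X\setminus Z)\le2$ and both $Z$ and $X\setminus Z$ have mass at least $8$, we replace $X$ by $Z$ and $X\setminus Z$.

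The sum of $\max\{0,\operatorname{mass}(X)-8\}$ over all classes is initially at most $4\eta W$, and each step lowers it by at least $4$. The final crossing weight is therefore at most $3\eta W$. A step does not increase the mass of the complement of a set within its class. Hence only sets that are incident to a new crossing edge can become eligible, and the refinement takes linear time.

Call a strand \emph{exposed} if its crossing edges weigh at least $0.4/s_0$. Mark all strands that lie in a protrusion, or in a member of $\cZ(s_0)$ that contains an exposed strand. Let $E'$ consist of the crossing edges and the edges at marked strands. Every protrusion meets a member of the maximal family, so the protrusions cover volume at most $\gamma Ws_1^2f(s_1)=W/100$. There are at most $15\eta Ws_0$ exposed strands. Thus
\[
c(E')\le3\eta W+W/100+15\eta Ws_0^2f(s_0)\le W/50 .
\]

Let $S$ be a global cut such that $\tS$ $s_1$-grazes the partition, and hence also its refinement. We claim that $\delta(\tS)\subseteq E'$. Let $X$ be a class split by $\tS$, and let $Z$ be a part of volume at most $s_1$. Divide $Z$ into the components formed by bundles of weight at least $1/(100s_1^2)$. Each component $Z'$ lies in $\cZ(s_1)$ and satisfies $c(Z',Z\setminus Z')\le0.01$, so $c(Z',X\setminus Z')\le2$. Hence $Z'$ or $X\setminus Z'$ has mass less than $8$. If the latter happens for some component, then $X\setminus Z$ has mass less than $8$ and volume less than $8/\eta\le s_1$, and we use $X\setminus Z$ in place of $Z$. We may thus assume that all components have mass less than $8$, and so $d(Z')\le10$.

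A component of volume more than $s_0$ is a protrusion. Divide every other component further, now using the threshold $1/(100s_0^2)$. Each resulting set $Z''$ lies in $\cZ(s_0)$ and satisfies $c(Z'',Z\setminus Z'')\le0.02$. It is a proper subset of its side of $\tS$, since that side has volume more than $s_1$. By~\eqref{eq:side}, it has weight at least $0.4$ to vertices outside $X$, and so it contains an exposed strand. All of $Z$ is therefore marked, which proves the claim.

Let $E_0$ be the set of edges that lie in $E'$ for at least two thirds of the partitions. Then $c(E_0)\le0.03W$, and $\delta(\tS)\subseteq E_0$ for every global cut $S$. Apply Lemma~\ref{lem:contract} with $U=V(\Gamma)$.
\end{proof}

\section{A Classification of Protrusions}\label{sec:classification}

Let $U$ be a subset of a protrusion with $d(U)\le10$. For a set of strands $A\subseteq U$, let $\inn(A)=c(A,U\setminus A)$ and $\out(A)=c(A,V\setminus U)$. The \emph{distance} of $A$ and $B$ is $\out(A\triangle B)$. We call $A$ a \emph{trace} if $\inn(A)\le1+\alpha$ and
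\begin{equation}\label{eq:trace}
\inn(A)\le\inn(B)+\out(A\triangle B)+\alpha\qquad\text{for all sets of strands }B\subseteq U .
\end{equation}
The complement of a trace in $U$ is a trace. If $S$ is global, then $\tS\cap U$ is a trace. Indeed, both sides of $\tS$ have strands outside $U$, so $(\tS\setminus U)\cup B$ is a cut and weighs at least $1$.

The proof of the next lemma adapts Karger's method of counting cuts by tree packings~\cite{Karger}.

\begin{lemma}\label{lem:types}
There is a constant $K$, depending only on $\eps$, such that every family of traces with pairwise distances more than $\alpha$ has at most $K$ members.
\end{lemma}
\begin{proof}
Contract the complement of $U$ in $\Gamma$. No cut is lighter than $1$, so by the theorem of Nash-Williams~\cite{NW} there is a random spanning tree that contains each edge $e$ with probability at most $2c(e)$. Every trace $A$ has $d(A)\le12$. By Markov's inequality, there is a tree that has at most $48$ edges in $\delta(A)$ for at least half of the members $A$ of the family. Along a preorder of this tree, membership in such an $A$ changes at most $96$ times.

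Divide $U$ along the preorder into $O(1/\alpha)$ blocks, each of which is a single strand or has $\out$-value at most $\alpha/100$. Record for each block whether $A$ contains it, avoids it, or splits it. Two traces with the same record have distance at most $\alpha$. Hence $K=2\cdot3^{O(1/\alpha)}$ suffices.
\end{proof}

Let $\zeta=10^{-4}$. A \emph{window of width $w$} is a sequence $X_0,\ldots,X_{12}$ of disjoint sets of strands with the properties below. We call $X_1,\ldots,X_{11}$ its \emph{layers}, their union $R$ its \emph{body}, and $X_6$ its \emph{middle}.
\begin{compactenum}[(W1)]
\item We have $|c(X_i,X_{i+1})-w|\le\zeta$ for $0\le i\le11$. All other edges that leave a layer are called \emph{stray}; their total weight is at most $\zeta$.
\item If a set of strands $A\subseteq R$ contains at least half of the strands of some layer, then $d(A)\ge2w-\zeta$.
\item The edges of $\Gamma[X_6]$ weigh at least $12/\eps$.
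\end{compactenum}

\begin{lemma}\label{lem:classify}
There is a constant $s_0$, depending only on $\eps$, such that every protrusion $P$ contains a window or admits safe contractions inside $P$ that lower $W$ by at least $1$. One of the two can be found in time linear in the number of edges with an end in $P$.
\end{lemma}
\begin{proof}
Let $t_0=\lceil13/\eps\rceil$ and $t_{j+1}=32(10+2K2^{44t_j})+12$. Let $s_0=t_h$, where $h=\lceil10/\alpha\rceil$. Let $d_j$ be the minimum of $d(A)$ over all sets of strands $A\subseteq P$ of volume at least $t_j$. Since $1\le d_0\le\dots\le d_h\le10$, there is a $j$ with $d_{j+1}\le d_j+\alpha$. Let $U$ attain $d_{j+1}$, and set $t=t_j$ and $w=d(U)/2$. Then
\begin{equation}\label{eq:minimal}
d(A)\ge2w-\alpha\qquad\text{for every set }A\subseteq U\text{ of at least }t\text{ strands.}
\end{equation}

Suppose first that $U$ has at most $K2^{44t}$ traces. Let $E_0$ consist of $\delta(U)$ and the edges that leave a trace. Then $c(E_0)\le10+2K2^{44t}$, while $\Gamma[U]$ weighs at least $(t_{j+1}-10)/2\ge16c(E_0)+1$. Lemma~\ref{lem:contract} gives the contractions.

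Otherwise, Lemma~\ref{lem:types} yields a trace $A^*$ and a family $\cF$ of more than $2^{44t}$ traces within distance $\alpha$ of $A^*$. Let $x=\inn(A^*)$. Applying~\eqref{eq:trace} with $B=\emptyset$ and $B=U$ gives $x\le w+\alpha$. It also follows from~\eqref{eq:trace} that $\inn(A)\le x+2\alpha$ for $A\in\cF$, and that $\inn(B)\ge x-(i+1)\alpha$ for every set $B$ within distance $i\alpha$ of $A^*$.

We next show that among any three members of $\cF$, one is contained in the union of the other two. If not, each has a nonempty private part. This part has $\out$-value at most $2\alpha$ and hence $\inn$-value at least $1-2\alpha$. Inequality~\eqref{eq:three} in $\Gamma[U]$ gives $3(1-2\alpha)+(x-4\alpha)\le3(x+2\alpha)$, contradicting $x\le1+\alpha$.

Every union $A$ of members of $\cF$ is therefore the union of two members. It is within distance $2\alpha$ of $A^*$, and by~\eqref{eq:two},
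\begin{equation}\label{eq:union}
\inn(A)\le2(x+2\alpha)-(x-3\alpha)\le w+8\alpha .
\end{equation}

Let $p$ and $p'$ be the largest numbers of steps in a strictly increasing chain of unions, respectively intersections, of members of $\cF$. Then $|\cF|\le2^{p+p'}$ by induction. Indeed, choose an element that lies in some but not all members. The subfamily that avoids it has a smaller $p$, and the subfamily that contains it has a smaller $p'$. After complementing $A^*$ and all members of $\cF$ if necessary, we may thus assume that $p\ge22t$.

We obtain unions $A_0\subset\dots\subset A_{11}$ such that each $X_i=A_i\setminus A_{i-1}$ has at least $2t$ strands. Let $X_0=A_0$ and $X_{12}=U\setminus A_{11}$. Note that $\out(R)\le4\alpha$. Let $J_i=c(A_{i-1},U\setminus A_i)$ be the weight of the edges that jump over the layer $X_i$. By~\eqref{eq:minimal} and~\eqref{eq:union},
\[
2w-\alpha\le d(X_i)=\inn(A_{i-1})+\inn(A_i)-2J_i+\out(X_i)\le2w+20\alpha-2J_i .
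\]
Hence $J_i\le11\alpha$, and the stray edges weigh at most $125\alpha$. Each $c(X_i,X_{i+1})$ is at most $w+8\alpha$ by~\eqref{eq:union}. Since every layer has degree at least $2w-\alpha$, each is also at least $w-134\alpha$. As $134\alpha<\zeta$, this proves (W1). Property (W2) follows from~\eqref{eq:minimal}, and (W3) follows from $\vol(X_6)\ge2t_0$ and $d(X_6)\le11$.

Once the degrees and bundle weights in $P$ are known, all these sets are found by exhaustive search in constant time.
\end{proof}

\section{Reducing Windows}\label{sec:windows}

By (W1), every layer satisfies $1\le d(X_i)\le2w+3\zeta$, so consecutive layers are joined by weight at least $0.49$. If a layer is divided into two sets of strands, the larger has degree at least $2w-\zeta$ and the smaller at least $1$. The weight between them is thus at least $(1-4\zeta)/2$. Consequently, \emph{a cut of $\Gamma$ that splits a union of consecutive layers has weight at least $0.49$ inside this union}.

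\begin{lemma}\label{lem:through}
Let $S$ be a global cut that splits $X_6$. After exchanging its sides if necessary, there are $1\le i\le5$ and $7\le j\le11$ with $X_i\subseteq S$ and $X_j\cap S=\emptyset$.
\end{lemma}
\begin{proof}
The cut $\tS$ splits at most two layers, and $S$ splits at most two strands. Hence $S$ splits at most four layers, and there are unsplit layers $X_i$ and $X_j$ in the stated ranges. Let $Y$ be the union of the layers strictly between them. Suppose that $X_i$ and $X_j$ lie on the same side, say outside $S$. Then only stray edges join $S\cap Y$ to $S\setminus Y$. By~\eqref{eq:side}, we get $S\subseteq Y$. Since $Y$ lies in a protrusion, $S$ is local, a contradiction.
\end{proof}

We keep the notation $i$, $j$, and $Y$. A window is \emph{narrow} if $w\le0.999$, and \emph{wide} otherwise.

\begin{lemma}\label{lem:narrow}
The vertices in the middle of a narrow window can be ordered such that straightening is safe. This takes time linear in the number of edges with an end in $R$.
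\end{lemma}
\begin{proof}
Let $d_R$ be the cut function of $G[R]$. Call a vertex set $A$ \emph{cheap} if $X_1\subseteq A\subseteq R\setminus X_{11}$ and $d_R(A)\le w+3\zeta$.

Let $S$ be as in Lemma~\ref{lem:through}, and let $y$ be the weight of the edges of $\delta(S)$ that have an end in $Y$ and are not stray. The cut $S\setminus Y$ weighs at most $d(S)-y+w+2\zeta$. Since $S$ is optimal, $y\le w+2\zeta$. Hence $X_1\cup\dots\cup X_i\cup(S\cap Y)$ is a cheap set that agrees with $S$ on $X_6$.

Any two cheap sets $A$ and $B$ are nested. Otherwise, $A\setminus B$ and $B\setminus A$ are nonempty, and their edges that leave $R$ are stray. Then~\eqref{eq:two} gives $2-\zeta\le2(w+3\zeta)$, which is false.

Moreover, a cheap set cuts at most one strand edge, as $w+3\zeta<1-\eps$. It thus consists of whole strands and possibly a prefix or suffix of one further strand. These candidates form $O(1)$ chains of sets. By prefix sums along the chains, we find the cheap sets and count for each vertex how many of them contain it. We bucket sort $X_6$ by decreasing count. Since the cheap sets are nested, each of them meets $X_6$ in a prefix.
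\end{proof}

After straightening, we divide the new path into strands as follows. First, we contract its edges of weight more than $1+\eps$. Second, while an inner vertex $v$ of the path has no edge that leaves the path, we record the cut $\{v\}$ and contract the heavier edge at $v$, as in~\cite{PR}. If an optimal cut contains this edge and is not the recorded cut, then moving $v$ yields another optimal cut.

Third, we make both ends of the path strands of their own. We greedily divide the rest into subpaths, each of which is a single vertex or has weight at most $\eps$ to the outside of the path. For each subpath with several vertices, we choose a lightest edge among its own edges and the two adjoining path edges, and we break the subpath there. The one or two pieces become strands, numbered away from the chosen edge. They satisfy (i) to (iii).

Since $d(X_6)\le2$, we create at most $8/\eps+4$ strands. The path edges between them weigh less than $11/\eps$. By (W3), $W$ drops by at least $1$.

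A cut through a wide window spends almost all of its weight there. This determines the cut everywhere else.

\begin{lemma}\label{lem:wide}
Given wide windows with disjoint bodies, we can find a cut that is optimal if some global cut splits the middle of one of them. The time is $O(\min\{kW,\,m+W\log m\})$.
\end{lemma}
\begin{proof}
For each window, contract $X_1\cup\dots\cup X_5$ and $X_6\cup\dots\cup X_{11}$ in $\Gamma$. Let $F$ be the forest whose edges join these pairs of vertices. Call a cut \emph{slim} if exactly one edge of $F$ crosses it and its edges between different trees of $F$ weigh at most $1/200$. Lemma~\ref{lem:slim} in the appendix extends $F$ to a spanning tree $T$ in which every slim cut is a fundamental cut.

We compute the weights of all fundamental cuts in linear time~\cite[Lemma 5.1]{Karger}. Membership in them is tested by preorder numbers. For each window, we apply Lemma~\ref{lem:evaluate} to $Z=R$, where $V_1$ and $V_2$ are given by the fundamental cut of its edge in $F$.

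Let $S$ split the middle of a window, as in Lemma~\ref{lem:through}. By (W2), the set $X_i\cup(\tS\cap Y)$ has degree at least $2w-\zeta$. Its stray edges and its edges to $X_{i-1}$ account for at most $w+2\zeta$. Hence the edges of $\delta(\tS)$ that lie inside $R$ and have an end in $Y$ weigh at least $w-3\zeta$. All other edges of $\delta(\tS)$ weigh less than $0.002$ in total.

It follows that $\tS$ contains $X_1,\ldots,X_i$, avoids $X_j,\ldots,X_{11}$, and splits no other body. By Lemma~\ref{lem:round}, $S$ splits no strand outside $R$. The cut $(\tS\setminus R)\cup X_1\cup\dots\cup X_5$ therefore agrees with $S$ outside $R$ and differs from $\tS$ only in $Y$. Its edges that are not inside $R$ weigh at most $0.002+\zeta$. So it is slim, and $S$ splits neither $V_1$ nor $V_2$.
\end{proof}

Having recorded this cut, we contract the middle of every wide window. By (W3), each such contraction lowers $W$ by at least $1$.

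\section{A Linear Time Algorithm}\label{sec:algorithm}

Algorithm~\ref{alg:main} combines these steps. We call an iteration of its loop a \emph{round}.

\begin{algorithm}[t]
\caption{Minimum cut of a normalized graph.}\label{alg:main}
\begin{algorithmic}
\Procedure{MinCut}{$G$}
\State Make every vertex a strand;
\While{there are at least two strands}
  \State Record the cut of Corollary~\ref{cor:local};
  \State Choose a maximal family $\mathcal P$ of disjoint protrusions;
  \If{$|\mathcal P|<\gamma W$}
    \State Contract according to Lemma~\ref{lem:few};
  \Else
    \State Find contractions or a window in each $P\in\mathcal P$ (Lemma~\ref{lem:classify});
    \State Record the cut of Lemma~\ref{lem:wide} for the wide windows;
    \State Perform the contractions and contract the middles of the wide windows;
    \State Straighten the middles of the narrow windows (Lemma~\ref{lem:narrow});
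    \State Divide the new paths into strands;
  \EndIf
\EndWhile
\State If the last strand has an edge, record the cut at its lightest edge;
\State \Return the lightest recorded cut;
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:main}
On a normalized graph with $m$ edges and total weight $W_0$, Algorithm~\ref{alg:main} finds a minimum cut in time $O(\min\{kW_0,\,m\log m\})$.
\end{lemma}
\begin{proof}
The invariant is that an optimal cut has been recorded or $G$ still has one. Consider a round that starts with an optimal cut $S$. If $S$ is local or splits the middle of a wide window, the round records an optimal cut. Otherwise, the contractions and straightenings preserve $S$; they act on disjoint sets and do not interfere. Dividing the paths into strands then preserves or records some optimal cut. A strand that survives the round keeps all its edges and so remains a strand. No edge heavier than $2$ is left.

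Each round lowers $W$ by at least $\gamma W$, either by Lemma~\ref{lem:few} or because each of at least $\gamma W$ protrusions contributes $1$. The number of edges never grows and is $O(kW)$. Hence a round takes time $O(\min\{kW,\,m+W\log m\})$. The first bound sums to $O(kW_0)$. Since $1\le W\le2m$, there are $O(\log m)$ rounds, and the second bound sums to $O(m\log m)$.

In each round, we write out only the lightest of its cuts as a vertex set. At the end, we carry the best one back through the stored contractions. Both steps fit into the time bound.
\end{proof}

It remains to normalize the input. We may assume that it is connected and has integer weights, with minimum cut weight $\lambda$. In the weighted case, we first merge parallel edges, so that $\log m=O(\log n)$. If $\omega$ is the smallest weight in a maximum spanning tree, then $\omega\le\lambda\le m\omega$. We contract the edges heavier than $m\omega$, which leaves total weight at most $m^2\lambda$.

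We estimate $\lambda$ by Matula's method~\cite{Matula}, working on a copy of the graph. While the copy has $N\ge2$ vertices and weight $C$, we note the upper bound $2C/N$ on $\lambda$. We then compute an MA-ordering, rounding with precision $1/4$, and contract its $C/(4N)$-runs. This halves $C$. The total time is $O(m)$ for unit weights and $O(m\log n)$ in general. Some step destroys the last minimum cut, and then $\lambda>C/(4N)$ by Lemma~\ref{lem:NI}. The smallest noted bound $\Lambda$ thus satisfies $\lambda\le\Lambda\le8\lambda$.

Let $k_0=\lceil\Lambda/8\rceil$ and $k_{i+1}=\lfloor(1+\eps)k_i\rfloor+1$. Only $O(1)$ of these numbers are at most $\Lambda$, and one of them satisfies $k\le\lambda\le(1+\eps)k$. For each candidate $k$, we divide the weights by $k$, contract the edges heavier than $2$, and run Algorithm~\ref{alg:main}. A run is aborted if it fails or exceeds the time bound of Lemma~\ref{lem:main}. We evaluate the returned cuts in the input and keep the lightest. For unit weights, we have $kW_0\le m$. This proves:

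\begin{theorem}
A minimum cut of an undirected multigraph can be computed deterministically in time $O(n+m)$. For a connected graph with positive integer weights, it can be computed deterministically in time $O(m\log n)$.
\end{theorem}

\section{Conclusion}

We showed that edge-connectivity can be computed deterministically in linear time, whatever its value, and that weights cost at most one logarithmic factor. This factor arises because a round reduces the weight of the graph, whereas many light edges may survive it. We do not know whether it can be avoided.

If the graph is not $k$-edge-connected, the returned cut proves this. A positive answer rests on the correctness of the algorithm. It would be interesting to accompany it by a Mader sequence, as in~\cite{MNS}, in linear time with a constant independent of $k$.

\appendix

\section{Computing the Lightest Interval}

\begin{lemma}\label{lem:sweep}
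Given a cyclic order $u_1,\ldots,u_n$ of the vertices of a graph, a lightest cut among the intervals of this order can be found in time $O(n+m)$.
\end{lemma}
\begin{proof}
One side of each cut avoids $u_n$. For $j=1,\ldots,n-1$, we maintain the values $y_i=d(\{u_i,\ldots,u_j\})$ for $i\le j$. To advance to $j$, we append $y_j=0$ and add $d(u_j)$ to all values. Then, for each edge $e=u_lu_j$ with $l<j$, we subtract $2c(e)$ from $y_1,\ldots,y_l$.

Call $i$ \emph{active} if $y_i<y_h$ for all $h<i$. No update increases $y_h-y_i$ for $h<i$, so an inactive index stays inactive. The last active index attains the minimum. We store its value and a list of the active indices with the differences of consecutive values.

A subtraction changes only the difference in front of the first active index after $l$, or only the stored value if there is no such index. Starting at this position, we delete indices from the list until the values decrease strictly again. Each index is deleted at most once. Finding the first active index after $l$ is a union-find problem on a path and takes constant amortized time~\cite{GT}.
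\end{proof}

\section{Computing a Tree for All Slim Cuts}

Let $\Phi$ be a graph with at most $m$ edges, total weight at most $W$, and no cut lighter than $1$. Assume that its weights are multiples of $1/k$ and at most $2$. Let $F$ be a forest on $V(\Phi)$, in which isolated vertices count as trees, and let $\theta=1/200$. Recall that a cut is slim if exactly one edge of $F$ crosses it and its edges between different trees weigh at most $\theta$.

\begin{lemma}\label{lem:slim}
In time $O(\min\{kW,\,m+W\log m\})$, we can extend $F$ to a spanning tree by adding pairs of vertices that no slim cut separates.
\end{lemma}
\begin{proof}
Adding such pairs keeps every slim cut slim. Let $m'$ be the number of edges of $\Phi$. Round the weights down to multiples of $1/(2m')$, drop the edges of weight zero, and bucket sort the others by decreasing weight. All cuts still weigh at least $1/2$. We maintain a sorted list that contains all edges between different trees. If it has weight $C$ and there are $N\ge2$ trees, then $N\le4C$.

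Let $E'$ be a set of edges that leave a tree $T_1$ of $F$. A \emph{center} of $E'$ is a vertex $x$ of $T_1$ such that each component of $T_1-x$ carries at most half of the weight of $E'$. Suppose that $c(E')>2\theta$ and that the outer ends of $E'$ lie on one side of a slim cut. Then $x$ lies on this side, too. Otherwise, this side would meet only one component of $T_1-x$, and at least half of the weight of $E'$ would cross the cut.

A \emph{step} takes the shortest initial segment $A$ of the list with weight at least $C/2$. It considers the graph that $A$ forms on the trees and proposes pairs of two kinds.
\begin{compactitem}
\item For each bundle of weight more than $2\theta$, it proposes the centers of the bundle in its two trees. A slim cut splits only one tree, so it does not separate these centers.
\item For the other bundles, it computes the $3\theta$-runs of an MA-ordering, rounding with precision $1/10$. For each tree whose edges in these bundles within its run weigh more than $2\theta$, it takes a center of these edges. It proposes a path through the centers of each run.
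\end{compactitem}
For the second kind, apply Lemma~\ref{lem:switch} to a slim cut, with $B$ consisting of the tree that it splits. Every switch $v$ has $a(v)\le3\theta$ and so starts a run. The unsplit trees of a run thus lie on one side, and so do all centers of the run.

We add a maximal set of proposed pairs that keeps $F$ a forest. Then we delete from the list the edges of $A$ that lie within a tree. The surviving edges of $A$ weigh at most $3\theta N+C/10+2\theta N\le C/5$. Hence the weight of the list drops to at most $0.7C$, and one tree is left after $O(\log m)$ steps.

Between steps, we keep a reduced forest, in which vertices of degree at most two without listed edges are repeatedly removed or suppressed. To find the centers, we radix sort the ends of each set $E'$ by preorder and build the subtree that they span, with paths suppressed, using constant time lowest common ancestor queries~\cite{HT,GMW}. A step thus takes time linear in $|A|$ and the size of the reduced forest. This size is $O(W)$. It is also $O(kC)$, because each listed edge weighs at least $1/(2k)$. The sizes therefore sum to $O(\min\{kW,\,W\log m\})$.

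It remains to bound the sum of $|A|$. Let $C_i$ be the total weight of the edges of weight at most $2^i$. If the last edge of $A$ has weight in $(2^{i-1},2^i]$, then $|A|\le2C/2^i$ and $C\le2C_i$. As $C$ falls geometrically, all such steps together contribute $O(C_i/2^i)$. Finally, $\sum_iC_i/2^i\le2m'\le2\min\{m,kW\}$.
\end{proof}

\end{document}
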